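\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}\newcommand{\bA}{\mathbb A}\newcommand{\bB}{\mathbb B}
\newcommand{\kg}{\mathfrak g}\newcommand{\kh}{\mathfrak h}\newcommand{\kz}{\mathfrak z}
\newcommand{\kl}{\mathfrak l}\newcommand{\km}{\mathfrak m}\newcommand{\ks}{\mathfrak s}
\newcommand{\tg}{\widetilde{\mathfrak g}}\newcommand{\bG}{\mathbf G}
\newcommand{\cF}{\mathcal F}\newcommand{\cW}{\mathcal W}\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}\newcommand{\uF}{\underline F}
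\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\inj}{inj}\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{d}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\SO}{SO}
\newcommand{\bfparagraph}[1]{\par\medskip\noindent{\bfseries #1}}

\title[Semisimple random walks on arithmetic quotients]{Effective equidistribution of semisimple random walks on arithmetic homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G/\Lambda$ be an irreducible arithmetic quotient of a semisimple Lie group. Let $\mu$ be a probability measure on $G$ whose support generates a group with connected semisimple Zariski closure $H$, without compact factors and contained in no proper normal subgroup.

For $H\neq G$, we prove that the $\mu$-walk equidistributes at an exponential rate, up to a delay which measures how high the starting point is in a cusp and how close it is to a proper closed invariant set of small height. The group $H$ may be any real form, its centralizer is arbitrary, and $\mu$ need not have algebraic entries. For $H=G$, we extend the effective theorems of B\'enard and He from simple to semisimple groups.

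The proof replaces the dimensional bootstrap by the study of a walk of least entropy.
\end{abstract}

\maketitle

\section{Introduction}

Benoist and Quint \cite{BQ13} proved that a random walk with bounded steps on a finite volume homogeneous space $G/\Lambda$ equidistributes, in Ces\`aro average, inside a homogeneous subspace. Their hypothesis is that the steps generate a group whose Zariski closure $H$ is semisimple without compact factors. Their method gives no rate.

On tori, exponential rates were obtained by Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM}, and by He and de Saxc\'e \cite{HS} for every semisimple $H$. On quotients of semisimple groups they are due to B\'enard and He, first for $\SO(2,1)$ and $\SO(3,1)$ \cite{BH24}, then for all simple groups \cite{BH25}. To our knowledge \cite{BH25} is the strongest result available. It requires $H=G$ and $G$ simple, so that $H$ acts irreducibly on the Lie algebra and no intermediate subgroup exists. See \cite{BZ} for non-linear versions of \cite{BH24}. Proper subgroups $H$ appear in the neighbouring theory of effective equidistribution for closed orbits \cite{EMV} and for unipotent flows, see \cite{LMW,LMY} and the references in \cite{BH25}.

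This paper removes both requirements. The Lie algebra may be a reducible $H$-module, with multiplicities and with fixed vectors.

\subsection{Statement of the main results}
Let $G$ be a connected semisimple real linear group without compact factors, $\kg$ its Lie algebra, and $\Lambda$ an irreducible lattice. Equip $X=G/\Lambda$ with the quotient of a right-invariant Riemannian metric. Write $m_X$ for the Haar probability measure, $x_0=\Lambda/\Lambda$ for the base point, and $\inj$ for the injectivity radius. The norm $\|f\|_{\Lip}$ is the sum of the supremum norm and the Lipschitz constant.

Let $\mu$ be a probability measure on $G$ such that $\int\|\Ad g\|^s\,d\mu(g)<\infty$ for some $s>0$. Let $\Gamma_\mu$ be the group generated by its support, $H$ the Zariski closure of $\Ad(\Gamma_\mu)$, and $\kh\subseteq\kg$ the Lie algebra of $H$. Throughout the paper we assume:
\begin{quote}
$H$ is Zariski-connected and semisimple without compact factors, and $\kh$ lies in no proper ideal of $\kg$.
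\end{quote}
The last condition is automatic if $G$ is simple and $H$ is non-trivial.

\bfparagraph{Walks on a proper subgroup.}
Suppose that $\Lambda$ is arithmetic. There is then a $\Q$-simple adjoint group $\bG$ with $\bG(\R)^\circ=\Ad(G)\times K$, where $K$ is compact, such that $\Ad(\Lambda)$ is the projection of an arithmetic subgroup of $\bG(\Q)$. This subgroup preserves a lattice $\tg_\Z$ in the Lie algebra $\tg=\kg\oplus\operatorname{Lie}(K)$. Fix a $K$-invariant Euclidean norm on $\tg$. The lattice $\Ad(b)\tg_\Z$ depends only on the point $x=b\Lambda$, up to the action of $K$.

Let $W_R\subseteq X$ be the set of points $b\Lambda$ such that some subgroup of $\Ad(b)\tg_\Z$ spans a proper non-zero $H$-invariant subspace and has covolume at most $R$ in it. This set is closed, $\Gamma_\mu$-invariant and $m_X$-null, so a walk started in it cannot equidistribute. Each of its points lies on a closed orbit of a proper subgroup containing $\Gamma_\mu$, namely the stabilizer of the corresponding wedge product.

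\begin{thm}[Effective equidistribution, proper subgroups]\label{thm:A}
Assume that $\Lambda$ is arithmetic and $\kh\neq\kg$. There is $A>0$ such that for all $x\in X$, $R\geq2$ and $f\in\Lip(X)$,
\[
|\mu^{*n}*\delta_x(f)-m_X(f)|\leq R^{-1}\|f\|_{\Lip}
\]
whenever $n\geq A\log R+A\max\{|\log\dist(x,W_{R^A})|,\ \dist(x,x_0)\}$.
\end{thm}

If $W_{R^A}$ is empty, the term involving it is omitted. The theorem shows that the convergence is exponential from every point satisfying $\dist(x,W_R)\geq D^{-1}R^{-D}$ for some $D$ and all $R\ge2$. Nothing is assumed about the entries of the matrices charged by $\mu$, and the exceptional sets depend on $\mu$ only through $H$.

\bfparagraph{Zariski-dense walks.}
When $\kh=\kg$, the obstruction comes from finite orbits. Let $W_{\mu,R}$ be the set of points whose $\Gamma_\mu$-orbit has at most $R$ elements.

\begin{thm}[Effective equidistribution, Zariski-dense case]\label{thm:B}
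Assume that $\kh=\kg$.
\begin{enumerate}[label=(\roman*)]
\item For every $\kappa>0$ there is $\eps>0$ with the following property. Let $\delta\in(0,\eps]$ and let $\nu$ be a probability measure on $X$ such that $\nu(B_\rho(x))\leq\rho^\kappa$ for all $x\in X$ and $\rho\in[\delta,\delta^\eps]$. Then for $n\geq|\log\delta|$ and $\|f\|_{\Lip}\leq1$,
\[
|\mu^{*n}*\nu(f)-m_X(f)|\leq\delta^\eps+2\nu\{\inj\leq\delta^\eps\}.
\]
\item Suppose that $\Lambda$ is arithmetic, that $\mu$ is finitely supported, and that $\Ad(\Gamma_\mu)$ and $\Ad(\Lambda)$ have algebraic entries in a common basis. Then the conclusion of Theorem~\ref{thm:A} holds with $W_{\mu,R^A}$ in place of $W_{R^A}$.
\end{enumerate}
\end{thm}

For simple $G$, Theorem~\ref{thm:B} is \cite[Theorems 1.2 and 1.3]{BH25}. We reprove that case on the way and do not use it. The new case is that of irreducible lattices in products.

\bfparagraph{Further discussions.}
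The rates are exponential, but $A$ and $\eps$ come from a compactness argument and we do not compute them. Our results also fall short of a complete effective form of \cite{BQ13}. We do not describe the limit inside a proper closed orbit, we do not treat reducible lattices or disconnected $H$, and Theorem~\ref{thm:A} uses the arithmeticity of $\Lambda$.

\subsection{Ideas of the proof}
As in \cite{BH24}, it suffices to show that the law of the walk has almost full dimension at some exponentially small scale, because a spectral gap then gives equidistribution. We do not increase the dimension step by step. We pass to a limit in which subexponential factors are ignored, and choose a walk of least entropy among those which avoid the obstructions.

\bfparagraph{Subcritical estimate.} A submodularity argument shows that entropy does not decrease in time, so that an extremal walk realizes equality. Submodularity was brought to this problem in \cite{BH24}. Our Lemma~\ref{lem:sub} plays the role of the subcritical estimates of \cite{BH25}, and its proof follows the uniqueness argument for Harder--Narasimhan filtrations.

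\bfparagraph{Local structure.} Equality forces the local pieces of the law to split as products along many pairs of complementary subspaces. Using the Fourier decay theorem of He and de Saxc\'e, we show that such a measure is uniform on an $H$-submodule. This is the only input from additive combinatorics.

\bfparagraph{Closing.} We propagate this structure to the macroscopic scale. A commutator argument, modelled on the high entropy method of Einsiedler and Katok \cite{EK}, shows that the submodule is a subalgebra. The walk is then trapped near pieces of orbits of a proper subgroup. Its Furstenberg entropy vanishes, and this produces a nearly invariant rational subspace.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects known facts and proves an avoidance estimate. Section~\ref{sec:ent} sets up the limit and proves the subcritical estimate. Section~\ref{sec:split} is about split measures. Section~\ref{sec:contact} analyses the case of equality, and Section~\ref{sec:full} deduces full dimension. The theorems are proved in Section~\ref{sec:main}.

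\subsection{Conventions and notations}
Constants depend on $X$ and $\mu$ unless stated otherwise, and $c,C$ may change from line to line. We choose the Euclidean structure on $\kg$ so that $H$ is self-adjoint. This does not affect the statements. We often write $gv$ for $\Ad(g)v$. The ball of radius $\rho$ in a Euclidean space $V$ is $B^V_\rho$, and $[S:S']=\vol(S)/\vol(S')$. A \emph{submodule} is an $H$-invariant subspace. In a representation of $H$ we write $v=v^0+v^\perp$, where $v^0$ is fixed and $v^\perp$ lies in the sum of the non-trivial irreducible submodules.

\section{Preliminaries}\label{sec:prelim}

\subsection{Random flags}
Let $\kg=\kg_0\oplus\kg_1\oplus\dots\oplus\kg_m$ be the isotypic decomposition under $H$, where $\kg_0=\kz$ is the space of fixed vectors, possibly zero. Set $\kg'=\kg_1\oplus\dots\oplus\kg_m$. The group $Z$ generated by $\exp\kz$ commutes with $\Gamma_\mu$. The \emph{dimension vector} of a submodule $V\subseteq\kg'$ is $(\dim V\cap\kg_j)_{1\le j\leq m}$.

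The Lyapunov vector $\sigma$ of $\mu$ lies in the open Weyl chamber of $H$ \cite[Theorem 10.9]{BQ16}. For $j\geq1$, let $p\mapsto\lambda_j(p)$, $p\in(0,1)$, be the quantile function of the eigenvalues of $\sigma$ on $\kg_j$. Its extreme values satisfy $\lambda_j^-<0<\lambda_j^+$. The vector $\lambda(p)\in\R^m$ takes finitely many values, including $\lambda^-$ and $\lambda^+$, and $\int_0^1\lambda(p)\,dp=0$.

Let $\kg'_{\leq t}$ be the sum of the eigenspaces of $\sigma$ in $\kg'$ with eigenvalue at most $t$. These spaces are preserved by the minimal parabolic subgroup $P$ attached to the negative roots. Set $\cF=H/P$. If $\Ad g=k\exp(a)k'$ is a Cartan decomposition in $H$, put $\xi(g)=k'^{-1}P$, and let $\varsigma_n$ be the law of $\xi(g)$ under $\mu^{*n}$.

For $\xi\in\cF$, let $E_\xi$ be the translate by $\xi$ of the sum of the lowest weight spaces of $\kg_1,\dots,\kg_m$. Let $E'_\xi$ be the translate of the sum of all their weight spaces except the highest ones. Then $E_\xi\subseteq E'_\xi$. If $\omega=(\xi,\xi')$ is a pair of opposite flags, then $\kg'=E_{\xi'}\oplus E'_\xi$, and we write $\pi_\omega$ for the projection onto $E_{\xi'}$ along $E'_\xi$.

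We use three standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item For every $\eta>0$, the $\mu^{*n}$-probability that $\|a-n\sigma\|\geq\eta n$ is exponentially small \cite[Theorem 13.17]{BQ16}.
\item In a representation of $H$ without fixed vectors, $\int\|g^{\pm1}v\|^{-s}d\mu^{*n}(g)\ll e^{-cn}\|v\|^{-s}$ for some $s,c>0$ \cite[Lemma 4.2]{EM}.
\item Embed $\cF$ as the orbit of the lowest weight line in a proximal irreducible representation, and evaluate forms on unit vectors. If $q$ is a non-zero multihomogeneous form on $\cF^M$, then
\[
\varsigma_n^{\otimes M}\{|q|\leq\rho\sup|q|\}\ll\rho^\kappa\qquad(\rho\geq e^{-n}),
\]
with constants depending only on $\mu$, $M$ and the degrees of $q$.
\end{enumerate}
For $M=1$, the form in (F3) is linear on a Cartan power of the representation, and the estimate is Guivarc'h's regularity theorem, see \cite[Lemma 4.5]{BFLM} and \cite[Chapter 14]{BQ16}. The general case follows by Fubini's theorem.

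\subsection{Spectral gap and avoidance}
The Markov operator $P_\mu$ has spectral radius less than $1$ on $L^2_0(X)$. Indeed, $G$ has no almost invariant vectors there \cite[Lemma 3]{Bekka}, and the projection of $\Gamma_\mu$ to each simple factor has non-amenable closure, so \cite[Theorem C]{Shalom} applies.

In the rest of this section $\Lambda$ is arithmetic. A \emph{monomial} at $x=b\Lambda$ is a non-zero wedge product of at least one and fewer than $\dim\tg$ vectors of $\Ad(b)\tg_\Z$. For $R\geq1$ define
\[
\theta_R(x)=\min\bigl(\{1\}\cup\{\|v^\perp\| : v\text{ a monomial at }x,\ \|v^0\|\leq R\}\bigr).
\]
By reduction theory, the following quantities are bounded by powers of one another, up to constants: $\inj(x)^{-1}$, $e^{\dist(x,x_0)}$, the least value of $\|\Ad b\|$ with $x=b\Lambda$, and the inverse length of a shortest non-zero vector of $\Ad(b)\tg_\Z$.

We will often use the following consequence of Cramer's rule. If $T$ is an integer matrix of bounded size and norm at most $Q\geq2$, then $\ker T$ has an integer basis of norm at most $Q^C$, and $\dist(v,\ker T)\leq Q^C\|Tv\|$ for all $v$.

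\begin{lemma}[Comparison]\label{lem:comp}
For $R\geq2$ and $x\in X$, we have
\[
|\log\theta_R(x)|\ll\log R+\dist(x,x_0)+|\log\dist(x,W_{4R})|.
\]
\end{lemma}

\begin{proof}
Suppose that a sequence of subalgebras of $\tg$ converges to a subalgebra containing $\kh$. By the stability of semisimple subalgebras \cite{PR}, its terms contain images of $\kh$ under homomorphisms tending to the inclusion. By Whitehead's lemma these are conjugate to the inclusion, by elements tending to the identity.

For $\rho>0$, consider the subalgebras $\km$ such that every unit vector of $\kh$ is $\rho$-close to $\km$. Take the supremum over them of $\inf\{\|q-1\|:q\in\bG(\R)^\circ,\ \kh\subseteq q\km\}$. This is a semialgebraic function of $\rho$, and we have just seen that it tends to $0$. It is therefore $O(\rho^c)$ for small $\rho$.

Now let $v$ be a monomial realizing $\theta=\theta_R(x)<1$, and set $Q=Re^{\dist(x,x_0)}$. The annihilator $\km$ of $v$ in $\tg$ is, after translation by $b^{-1}$, the kernel of an integer matrix of norm at most $Q^C$. Hence unit vectors of $\kh$ are $Q^C\theta$-close to $\km$. If $Q^C\theta$ is small, we get $q$ at distance $O((Q^C\theta)^c)$ from the identity such that $qv$ is $H$-fixed. So $x$ is within this distance of $W_{4R}$.
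\end{proof}

\begin{lemma}[Avoidance]\label{lem:avoid}
There are $c,C_0>0$ such that for $R\geq r\geq2$ and $k\geq C_0(|\log\theta_R(x)|+\dist(x,x_0))$,
\[
\mu^{*k}*\delta_x\{\inj\leq r^{-1}\}\ll r^{-c},\qquad
\mu^{*k}*\delta_x\{\theta_r\leq r^{-C_0}\}\ll r^{-c}.
\]
\end{lemma}

\begin{proof}
Benoist and Quint \cite[\S5]{BQ12} construct a function $\phi$ on the space of lattices such that $P_\mu^{n_0}\phi^s\leq a\phi^s+C$ for some $n_0\geq1$, $s>0$ and $a<1$. It is the maximum, over the monomials $v$ with $\|v^0\|$ below a small threshold, of a minimum of negative powers of the norms of the isotypic components of $v^\perp$. Thus $\inj^{-c}\ll1+\phi\ll\theta_1^{-C}$, and $g$ changes $\phi$ by a factor at most $C\|\Ad g\|^C$. If $y_j$ is the position at time $j$, it follows that for some $s>0$,
\begin{equation}\label{eq:rec}
\E\inj(y_j)^{-s}\ll1+e^{-cj}\theta_1(x)^{-C}.
\end{equation}
This gives the first bound.

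Suppose that $\theta_r(y_k)\leq\rho<1$, and follow a monomial $v$ witnessing this back in time. Its component $v^0$ does not change. Let $j$ be least such that $\|v^\perp\|\leq1$ at all times from $j$ to $k$. At time $j$, it is one of $O((r/\inj(y_j))^C)$ monomials. Moreover $\|v^\perp\|\geq\eta_j$ at that time, where $\eta_0=\theta_R(x)$ and, for $j>0$, $\eta_j=\|\Ad g\|^{-C}$ with $g$ the step leading to $y_j$.

By (F2), the conditional probability of this scenario given the first $j$ steps is at most
\[
\Xi_j=Ce^{-c(k-j)}(\rho/\eta_j)^s(r/\inj(y_j))^C.
\]
It is also at most $\Xi_j^t$ for every $t\in(0,1)$. Take $t$ small and use Cauchy--Schwarz, \eqref{eq:rec} and the exponential moment. Summing over $j$, we find that the probability of $\theta_r(y_k)\le\rho$ is
\[
\ll(\rho^sr^C)^t\bigl(1+e^{-ck}(\theta_R(x)\inj(x))^{-C}\bigr).
\]
Choose $\rho=r^{-C_0}$ with $C_0$ large.
\end{proof}

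\section{Entropy of walks}\label{sec:ent}

\subsection{Limits and shapes}
In Sections~\ref{sec:ent} to~\ref{sec:full}, all objects are sequences with a common index, which we omit. One of them is a real parameter $N\to\infty$. Limits, the symbol $o(\cdot)$ and the validity of statements refer to a fixed non-principal ultrafilter. Real exponents such as $\tau,r,h,\eta$ do not depend on the index. ``With high probability'' means with probability $1-o(1)$.

We repeatedly use a \emph{diagonal argument}. Suppose that any finite part of a countable list of inequalities can be satisfied with arbitrarily small errors. Letting the accuracy improve slowly with the index gives a sequence which satisfies all of them in the limit.

A law is \emph{close} to another one if its relative entropy with respect to it is $o(N)$. In that case, an event of probability at most $e^{-cN}$ for the second law has probability $o(1)$ for the first. An event of probability bounded below for the first law has probability at least $e^{-o(N)}$ for the second.

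A \emph{shape} is a centred ellipsoid $S\subseteq\kg$ containing $e^{-N^2}B_1^\kg$. We identify convex bodies that agree up to a dilation by $e^{o(N)}$. Thus sums and intersections of shapes are shapes. The \emph{margin} of $S$ is the supremum of the $r$ such that
\[
S\subseteq e^{-rN}B^\kg_1\qquad\text{and}\qquad[S,S]\subseteq e^{-rN}S.
\]
If the margin is positive, then $\exp(S)^2\subseteq\exp(3S)$. A maximal separated set then partitions $\{\inj\geq e^{-o(N)}\}$ into \emph{$S$-cells} comparable to the sets $\exp(S)x$. Let $\Ent(x;S)$ be the Shannon entropy of the cell of a random point $x$. It is independent of the choices up to $o(N)$, and for $S'\subseteq S$, up to the same error,
\begin{equation}\label{eq:lip}
0\leq\Ent(x;S')-\Ent(x;S)\leq\log[S:S'].
\end{equation}
The same notation is used for random vectors and Euclidean tilings.

An \emph{$H$-shape} is the image of the unit ball under a linear automorphism commuting with $H$. Two $H$-shapes can be diagonalized along a common decomposition into irreducible submodules. For $u\in\R^{m+1}$, let $B[u]$ be the image of $B$ under the map that multiplies $\kg_j$ by $e^{-u_jN}$, and let $B_u=B_1^\kg[u]$. We embed $\R^m$ in $\R^{m+1}$ by setting $u_0=0$, and equip it with the supremum norm. For a scalar $h$, we write $B[h]$ for $B[(0,h,\dots,h)]$.

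If $B$ has margin at least $r$, the Campbell--Hausdorff formula shows that the group law on $B[-r/10]$ is addition modulo $B[r/10]$. For shapes between these two, cells may therefore be taken to be Euclidean tiles in the exponential chart of a $B[-r/10]$-cell.

\begin{definition}[Walks]
A \emph{walk} on $[-T,0]$, where $T\in(0,\infty]$, is a random path $(x_k)_{-n\leq k\leq0}$ with $x_{k+1}=g_kx_k$ and $n/N\to T$, such that:
\begin{enumerate}[label=(\alph*)]
\item the law of $(x_{-n},g_{-n},\dots,g_{-1})$ is at most $e^{o(N)}\nu\otimes\mu^{\otimes n}$, for some probability measure $\nu$;
\item almost surely and uniformly in $k\leq k'$, we have $\inj(x_k)\geq e^{-o(N)}$, and the Cartan projection of $g_{k'-1}\cdots g_k$ is $(k'-k)\sigma+o(N)$.
\end{enumerate}
A \emph{sub-walk} is a walk whose law is at most $e^{o(N)}$ times that of the given one.
\end{definition}

For real $\tau$, we write $x_\tau$ for the position at step $\lfloor\tau N\rfloor$. By (a), it has mutual information $o(N)$ with the later steps. For $S$ of positive margin, set
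\[
F(\tau,S)=\lim\frac{\Ent(x_\tau;S)}N,\qquad \uF(\tau,S)=\inf_{\text{sub-walks}}F(\tau,S).
\]

\begin{lemma}\label{lem:cells}
Some sub-walk visits at most $e^{(\uF(\tau,S)+o(1))N}$ $S$-cells at time $\tau$. After removing an event of probability $o(1)$, every $S$-cell has probability at most $e^{-(\uF(\tau,S)-o(1))N}$ at time $\tau$.
\end{lemma}

\begin{proof}
Let $\eta>0$, and take a sub-walk with $F\leq\uF+\eta$. By Markov's inequality, the cells of mass at least $e^{-(\uF+2\eta)N}$ have total mass at least $N^{-O(1)}$. Restrict to them and let $\eta\to0$ diagonally. For the second claim, there are at most $e^{(\uF-\eta)N}$ cells heavier than $e^{-(\uF-\eta)N}$. Their union cannot carry a sub-walk, so its mass is $o(1)$.
\end{proof}

Sections~\ref{sec:ent} to~\ref{sec:contact} only involve differences of entropies. They remain valid if an \emph{offset} $A_N=O(N^2)$ is subtracted from $\Ent$ in the definition of $F$, numbers of cells being multiplied by $e^{A_N}$. We use this once, in Step 1 of Section~\ref{sec:full}.

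\subsection{Subcritical estimate}
Fix a walk and an $H$-shape $B=cB_1^\kg$ of margin at least $r$. Let $g$ be the product of the steps between times $\tau$ and $\tau+s$, where $s>0$. Let $\xi_1,\xi_2,\dots$ be conditionally independent copies of $\xi(g)$ given $x_\tau$, and set $\varsigma=\varsigma_{\lfloor sN\rfloor}$. By (a), the law of $(x_\tau,\xi_1,\dots,\xi_M)$ is close to $\operatorname{law}(x_\tau)\otimes\varsigma^{\otimes M}$. By (F3), any non-zero rational function of the flags has modulus between $e^{-o(N)}$ and $e^{o(N)}$ with high probability.

Consider the subspaces obtained from the $\xi_i\kg'_{\leq t}$ and from $\kg_1,\dots,\kg_m$ by finitely many sums and intersections. We regard them as rational functions of the flags. They are $H$-equivariant and invariant under the commutant of $H$.

A \emph{filtration} $U=(U_t)_{t\in\R}$ is an increasing right-continuous family of such subspaces, going from $0$ to $\kg'$, with jumps in $[-r/10,r/10]$. Sums and intersections of filtrations are taken for each $t$. Put
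\[
S_U=c\Bigl(B_1^\kz+\sum_te^{-tN}B_1^{U_t}\Bigr),\qquad
e(U)=\lim\frac1N\Ent(x_\tau;S_U\mid\text{flags}),
\]
where $t$ runs over the jumps. Conditioning on finitely many additional flags does not change $e(U)$. Let $q_U(p)\in\R^m$ be the vector of $p$-quantiles of the distribution functions $t\mapsto\dim(U_t\cap\kg_j)/\dim\kg_j$.

Constant filtrations give the shapes $B[v]$ with $v\in\R^m$. By (b), $g^{-1}B[v]$ is the shape of a filtration with $q_U(p)=v+s\lambda(p)$, provided $|v|$ and $s$ are small compared with $r$.

\begin{lemma}[Subcritical estimate]\label{lem:sub}
For all filtrations $U,U'$,
\[
e(U\cap U')+e(U+U')\leq e(U)+e(U'),\qquad
e(U)\geq\int_0^1F(\tau,B[q_U(p)])\,dp.
\]
\end{lemma}

\begin{proof}
Two filtrations have a common adapted basis over the field of rational functions. With high probability, the matrix of this basis and its inverse are bounded by $e^{o(N)}$. In this basis the four shapes are coordinate boxes, and the first inequality is the submodularity of Shannon entropy. The exceptional event contributes $o(N)$, since all entropies conditional on a $B[-r/10]$-cell are $O(N)$.

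For the second inequality, consider only filtrations with jumps in a fixed finite set $\cT$. Let $\psi(U)$ be any linear combination of the numbers $\dim(U_t\cap\kg_j)$ with $t\in\cT$. We claim that the infimum of $e-\psi$ is attained at a constant filtration.

For $\eta>0$, set
\[
\Psi(U)=e(U)-\psi(U)-\eta\sum_{t\in\cT}(\dim U_t)^2,
\]
and choose $U$ with $\Psi(U)<\inf\Psi+\eta$. Let $U'$ be the same function evaluated at a disjoint set of flags. By exchangeability, $\Psi(U')=\Psi(U)$. If $U\neq U'$, the first inequality and the strict convexity of the square give
\[
\Psi(U\cap U')+\Psi(U+U')\leq2\Psi(U)-2\eta<2\inf\Psi,
\]
which is absurd. Hence $U$ does not depend on the flags. Each $U_t$ is then invariant under $H$ and under its commutant, so it is a sum of some of the $\kg_j$. Letting $\eta\to0$ proves the claim.

Now let $U$ be arbitrary. By the claim and linear programming duality, there is a probability measure $\varrho$ on $\cT^m$ whose marginals are the distributions attached to $U$, and such that $\int F(\tau,B[v])\,d\varrho(v)\leq e(U)$. The function $v\mapsto F(\tau,B[v])$ is submodular. Moving mass from two incomparable points to their coordinatewise minimum and maximum therefore preserves these properties, and it increases $\int(\sum_jv_j)^2d\varrho$. A measure maximizing this integral is carried by a chain, so it is the law of $q_U(p)$.
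\end{proof}

\begin{corollary}[Monotonicity]\label{cor:mono}
If $B$ has margin at least $r$ and $0<s\leq cr$, then
\begin{equation}\label{eq:sub}
F(\tau+s,B)\geq\lim\frac1N\Ent(x_{\tau+s};B\mid g)\geq\int_0^1F(\tau,B[s\lambda(p)])\,dp.
\end{equation}
For every $H$-shape $B$ of positive margin, $F(\tau,B)$ and $\uF(\tau,B)$ are non-decreasing in $\tau$.
\end{corollary}

\begin{proof}
Since $g\exp(S)x=\exp(gS)gx$, the middle term is the limit of $\Ent(x_\tau;g^{-1}B\mid g)/N$. So \eqref{eq:sub} follows from Lemma~\ref{lem:sub}.

By \eqref{eq:lip}, the function $v\mapsto F(\tau,B[v])$ is Lipschitz. Let $F_\eta(\tau,v)$ be its convolution with a bump function of width $\eta$. Its second derivatives are $O(1/\eta)$ and $\lambda$ has mean zero, so \eqref{eq:sub} gives $F_\eta(\tau+s,0)\geq F_\eta(\tau,0)-O(s^2/\eta)$. Subdividing a time interval shows that $F_\eta(\tau,0)$ is non-decreasing. Let $\eta\to0$.
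\end{proof}

\section{Split measures}\label{sec:split}

This section takes place in the vector space $\kg'$. We keep $\varsigma=\varsigma_{\lfloor sN\rfloor}$, with $s>0$ fixed.

\begin{proposition}[Split measures are uniform]\label{pr:split}
Let $R\subseteq S$ be $H$-shapes in $\kg'$ with $S\subseteq e^{O(N)}R$. Let $Y$ be a random vector in a translate of $S$. Let $\omega$ be a random pair of flags such that the law of $(Y,\omega)$ is close to $\operatorname{law}(Y)\otimes\varsigma^{\otimes2}$. Assume:
\begin{enumerate}[label=(\roman*)]
\item $\Ent(\pi_\omega Y;R\mid\omega)+\Ent((1-\pi_\omega)Y;R\mid\omega)\leq\Ent(Y;R)+o(N)$;
\item for every $\eta>0$ there is $c>0$ such that $Y$ lies with probability at most $e^{-cN}$ in any translate of any $H$-shape $S'$ with $R\subseteq S'\subseteq S$ and $[S:S']\geq e^{\eta N}$.
\end{enumerate}
Then $\Ent(Y;R)\geq\log[S:R]-o(N)$.
\end{proposition}

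By (F3), there is $L=e^{o(N)}$ such that $\|\pi_\omega\|\leq L$ with high probability, both for the given law and for $\varsigma^{\otimes2}$. We condition both laws on this event, which affects neither the hypotheses nor the conclusion. From now on $\varsigma'$ denotes the conditioned law of pairs, and $\pi,\pi_1,\pi_2,\dots$ are independent copies of $\pi_\omega$ under $\varsigma'$.

\subsection{Fourier decay}
Let $\bA\subseteq\End(\kg')$ be the linear span of $H$. It is a semisimple algebra, stable under transposition. It contains the projections $\pi_\omega$, since they commute with the commutant of $H$. We use the following case of \cite[Theorem 2.1]{HS}, where $\det$ is the determinant of multiplication on $\bA$.

\begin{thm}[He--de Saxc\'e]\label{thm:HS}
Given $\kappa>0$, there are $k\geq1$ and $\eps>0$ such that the following holds for every $t\in(0,\eps\kappa)$ and all small $\delta>0$. Let $b_1,\dots,b_k$ be independent random elements of $\bA$ of norm less than $\delta^{-\eps}$. Suppose that
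\[
\mathbb P\{|\det(b_i-a)|\leq\delta^\eps\}\leq\delta^t,\qquad
\mathbb P\{\dist(b_i,W)<\rho\}\leq\delta^{-\eps}\rho^\kappa
\]
for all $a\in\bA$, all proper affine subspaces $W$ and all $\rho\in[\delta,1]$. Then $|\E e^{2\pi i\varphi(b_1\cdots b_k)}|\leq\delta^{\eps t}$ for every linear form $\varphi$ of norm $\delta^{-1}$.
\end{thm}

\begin{lemma}[Products of projections]\label{lem:decay}
For $0<\eta<C$, there are $k_0\geq1$ and $c>0$ such that $|\E e^{i\varphi(\pi_1\cdots\pi_{k_0})}|\leq e^{-cN}$ for every linear form $\varphi$ on $\bA$ with $e^{\eta N}\leq\|\varphi\|\leq e^{CN}$.
\end{lemma}

\begin{proof}
The projections $\pi_\omega$ are the $H$-conjugates of the orthogonal projection onto the sum $E$ of the highest weight spaces. The algebra $\bB$ which they generate is stable under transposition, and $\bB E=\kg'$. Its commutant is normalized by $H$. An element of this commutant preserves $E$ and is determined by its restriction to $E$. A maximal unipotent subgroup of $H$ fixes $E$ pointwise, so it acts trivially on the commutant. As $H$ has no compact factor, so does $H$. The double commutant theorem gives $\bB=\bA$.

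Projections are idempotent, so for $l$ large the products of exactly $l$ of them span $\bA$. One such product is zero, because $E_\xi\subseteq E'_\xi$. Hence the differences of such products span $\bA$. They form an irreducible constructible set containing $0$, so the sums of $q=\dim\bA$ differences are Zariski-dense in $\bA$.

Let $a=\pi_1\cdots\pi_l$, and let $b$ be a sum of $q$ independent copies of $a$ minus $q$ further independent copies. Then $\|b\|\leq e^{o(N)}$, and $b$ is a rational function of the flags with Zariski-dense image. Let $Q$ be a polynomial on $\bA$ of degree at most $q$ with a coefficient of modulus at least $1$. By (F3), applied to the numerator of $Q(b)$,
\[
\mathbb P\{|Q(b)|\leq\rho\}\ll\max(\rho,e^{-sN})^{\kappa}.
\]
After decreasing $\kappa$, this is $O(\rho^\kappa)$ for all $\rho\geq e^{-CN}$. So independent copies $b_i$ of $b$ satisfy the hypotheses of Theorem~\ref{thm:HS}, with $\delta=2\pi/\|\varphi\|$ and $t=\eps\kappa/2$. Finally, H\"older's inequality, applied to one variable at a time, gives
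\[
|\E e^{i\varphi(a_1\cdots a_k)}|^{(2q)^k}\leq|\E e^{i\varphi(b_1\cdots b_k)}|
\]
for independent copies $a_i$ of $a$. Take $k_0=kl$.
\end{proof}

\subsection{Proof of Proposition \ref{pr:split}}
Applying a translation and an element of the commutant, we may assume that $Y\in S$ and that $S$ is the unit ball. Let $\nu_0$ be the law of $Y$. Inductively, let $\nu_{i+1}$ be the law of $\pi Y'+(1-\pi)Y''$, where $Y',Y''$ have law $\nu_i$ and the three variables are independent.

\smallskip\noindent\emph{Step 1: for every fixed $k$,}
\begin{equation}\label{eq:tree}
\Ent(Y;R)\geq-\log\max\nu_k(R\text{-cell})-o(N).
\end{equation}
Given $(Y,\omega)$, sample $Y'$ from the conditional law of $Y$ given $\omega$ and the cell of $\pi_\omega Y$. Independently, sample $Y''$ from its conditional law given $\omega$ and the cell of $(1-\pi_\omega)Y$. Both have law $\nu_0$, and $\pi_\omega Y'+(1-\pi_\omega)Y''\in Y+O(1)R$.

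By (i) and the data processing inequality, $Y'$ and $Y''$ have mutual information $o(N)$ given $\omega$. So the law of $(\omega,Y',Y'')$ is close to $\varsigma'\otimes\nu_0\otimes\nu_0$. Apply the same procedure to $Y'$ and to $Y''$, and continue to depth $k$. Relative entropies add up. We obtain a vector in $Y+e^{o(N)}R$ whose law is close to $\nu_k$, and \eqref{eq:tree} follows.

\smallskip\noindent\emph{Step 2: a first decay estimate.}
The Fourier transforms satisfy
\begin{equation}\label{eq:rec2}
\widehat\nu_{i+1}(\zeta)=\E\,\widehat\nu_i(\pi^T\zeta)\,\widehat\nu_i((1-\pi)^T\zeta).
\end{equation}
Fix $\eta>0$ and let $R^*$ be the polar of $R$. Suppose that $\zeta\in e^{\eta N}R^*$ and $\|\zeta\|\geq e^{3\eta N}$. Bounding the second factor in \eqref{eq:rec2} by $1$, we get
\[
|\widehat\nu_{k_0}(\zeta)|^2\leq\E\,e^{i\langle\zeta,\pi_1\cdots\pi_{k_0}w\rangle},
\]
where $w$ is the difference of two independent copies of $Y$.

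Let $|w|_\zeta$ be the norm of the linear form $a\mapsto\langle\zeta,aw\rangle$ on $\bA$, for the trace inner product. Its square is the quadratic form of $\sum_ia_i^T\zeta\zeta^Ta_i$, where $(a_i)$ is an orthonormal basis of $\bA$. This operator commutes with $\bA$ and has norm $\gg\|\zeta\|^2$. Hence
\[
\{w\in2S:|w|_\zeta\leq e^{-\eta N}\|\zeta\|\}
\]
is an $H$-shape of volume $O(e^{-\eta N})$. It contains $R$, because $|w|_\zeta\ll e^{\eta N}$ on $R$. By (ii), $w$ lies in it with probability at most $e^{-cN}$. For the other values of $w$ we apply Lemma~\ref{lem:decay}. Thus $|\widehat\nu_{k_0}(\zeta)|\leq e^{-cN}$, for some $k_0$ and $c>0$ depending on $\eta$.

\smallskip\noindent\emph{Step 3: amplification.}
Fix $k\geq k_0$. The maps $\pi^T$ and $(1-\pi)^T$ send $R^*$ into $2LR^*$. So if we start from $R^*$ and iterate \eqref{eq:rec2} at most $k$ times, all frequencies stay in $e^{\eta N}R^*$.

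One of $\pi^T\zeta$ and $(1-\pi)^T\zeta$ has norm at least $\|\zeta\|/2$. Therefore the bound of Step 2 holds for every $\widehat\nu_i$ with $k_0\leq i\leq k$, when $\|\zeta\|\geq2^ke^{3\eta N}$. Moreover, $\pi^T\zeta$ and $(1-\pi)^T\zeta$ are non-zero rational functions of the flags for every $\zeta\neq0$. By (F3), both have norm at least $e^{-\eta N}\|\zeta\|$ outside an event of probability $e^{-cN}$, uniformly in $\zeta$. Following the larger of the two frequencies in \eqref{eq:rec2}, we gain a factor $2e^{-cN}$ at each level. So
\[
|\widehat\nu_k(\zeta)|\leq(2e^{-cN})^{k-k_0}\qquad\text{for }\zeta\in R^*,\ \|\zeta\|\geq e^{5\eta N}.
\]
For $k$ large, this is at most $\vol(R)$. Testing against a majorant of an $R$-cell whose Fourier transform is supported in $R^*$, we obtain
\[
\nu_k(R\text{-cell})\ll\vol(R)\int_{R^*}|\widehat\nu_k|\ll\vol(R)\,e^{5\eta N\dim\kg'}.
\]
Combine this with \eqref{eq:tree} and let $\eta\to0$.\qed

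\section{The case of equality}\label{sec:contact}

\begin{definition}[Contact]
Let $B$ be an $H$-shape of margin at least $r>0$, and let $\alpha\in\R^m$. A walk has a \emph{contact} at $(\tau,B)$, of radius $r$ and slope $\alpha$, if
\[
\uF(\tau',B[v])\geq\ell(v):=\uF(\tau,B)+\alpha\cdot v
\]
for all $\tau'\in[\tau-r,\tau]$ and all $v\in\R^m$ with $|v|\leq r/10$.
\end{definition}

\subsection{Local structure}

\begin{proposition}[Plates]\label{pr:plates}
There is $c>0$, depending only on $\mu$, such that the following holds at any contact, with $h=cr$. There is a sub-walk for which $x_{\tau-r}$ visits at most $e^{(\ell(-h)+o(1))N}$ cells $Q$ of $B[-h]$, and lies in each of them in a single \emph{plate}
\[
\exp\bigl((V_Q\cap B[-h])+B[h]\bigr)z_Q.
\]
Here $z_Q\in X$, and $V_Q\subseteq\kg'$ is a submodule with dimension vector $\alpha$. In particular, $\uF(\tau-r,B[v])=\ell(v)$ for $|v|\leq h$.
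\end{proposition}

\begin{proof}
By Lemma~\ref{lem:cells}, we may assume that $x_\tau$ visits at most $e^{(\ell(0)+o(1))N}$ $B$-cells. Every sub-walk then has $F(\tau,B)=\ell(0)$, so Steps 1 and 2 apply to all sub-walks.

\smallskip\noindent\emph{Step 1: propagation of equality.}
Call $(\tau',v)$ \emph{tight} if $F(\tau',B[v])=\ell(v)$. By Corollary~\ref{cor:mono}, if $(\tau',v)$ is tight, then so are $(\tau'-s,v)$ and $(\tau'-s,v+s\lambda(p))$, as long as we stay in the range of the contact.

Since $\lambda$ has mean zero, every vector $v$ in the span of its values is a non-negative combination of them, with coefficients $O(|v|)$. So there is $c_1>0$ such that $(\tau',v)$ is tight for all $\tau'\in[\tau-r,\tau-r/2]$ and all $v$ in this span with $|v|\leq c_1r$.

\smallskip\noindent\emph{Step 2: splitting.}
Apply Lemma~\ref{lem:sub} at time $\tau-r$, with $s=c_2r$ and $c_2$ small compared with $c_1$. It gives $e(U)\geq\ell(\bar U)$, where $\bar U=\int q_U(p)\,dp$. The right side is modular in $U$. Hence the filtrations realizing equality are stable under sums and intersections. By Step 1 and \eqref{eq:sub}, they include those of $B[v]$ and of $g^{-1}B[v]$, for $v$ in the above span with $|v|=O(s)$.

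Let $\eps=c_3s$, with $c_3$ small in terms of the gaps between the eigenvalues of $\sigma$. Set $v^\pm=\pm\eps\lambda^+$ and $B^\pm=B[v^\pm]$, so that $B^+\subseteq B^-$. Comparing radii on each weight space, with $\xi=\xi(g)$, we find
\begin{align*}
g^{-1}B[v^+-s\lambda^+]\cap B^-&=(E'_\xi\cap B^-)+B^+,\\
g^{-1}B[v^--s\lambda^-]+B^+&=(E_\xi\cap B^-)+B^+.
\end{align*}
Both shapes therefore realize equality.

Let $Q$ be the $B^-$-cell of $x_{\tau-r}$, and let $Y$ be the $\kg'$-component of its exponential coordinate in $Q$. Set $R=B^+\cap\kg'$. Use the first shape with $\xi_1$ and the second with $\xi_2$, and put $\omega=(\xi_1,\xi_2)$. In each $\kg_j$, the dimensions of $E_\xi$ and $E'_\xi$ add up to $\dim\kg_j$. So, up to $o(N)$,
\begin{equation}\label{eq:splitQ}
\begin{aligned}
\Ent(\pi_\omega Y;R\mid Q,\omega)&+\Ent((1-\pi_\omega)Y;R\mid Q,\omega)\\
&=(\ell(v^+)-\ell(v^-))N=\Ent(Y;R\mid Q).
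\end{aligned}
\end{equation}

\smallskip\noindent\emph{Step 3: minimal boxes.}
Let $b$ be the infimum of the numbers with the following property: for some sub-walk, in each cell $Q$ the vector $Y$ lies in a translate of an $H$-shape $S_Q$ with
\[
R\subseteq S_Q\subseteq B^-\cap\kg',\qquad[S_Q:R]\leq e^{(b+o(1))N}.
\]
By a diagonal argument the infimum is attained. Pass to a sub-walk attaining it.

Fix $\eta>0$. There is $c>0$ such that, with high probability over $Q$, no translate of such a shape with exponent at most $b-\eta$ has conditional probability above $e^{-cN}$. Otherwise a diagonal argument with $c\to0$ would give a sub-walk contradicting the minimality of $b$.

By Markov's inequality and a diagonal argument, we can now choose one cell $Q$ in which this non-concentration holds for all $\eta$, in which the law of $(Y,\omega)$ is close to the product law, and in which \eqref{eq:splitQ} yields both hypothesis (i) of Proposition~\ref{pr:split} and the bound $\Ent(Y;R)\leq(\ell(v^+)-\ell(v^-))N+o(N)$. In this cell $[S_Q:R]\geq e^{(b-o(1))N}$, so hypothesis (ii) holds. The proposition gives $b\leq\ell(v^+)-\ell(v^-)$.

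\smallskip\noindent\emph{Step 4: conclusion.}
By Lemma~\ref{lem:cells}, we may also assume that at most $e^{(\ell(v^-)+o(1))N}$ cells $Q$ are visited. Diagonalize $S_Q$ relative to $B$, along irreducible submodules $W_i\subseteq\kg_{j(i)}$ depending on $Q$. Write its radii as $e^{-t_iN}$, with $t_i\in[v^-_{j(i)},v^+_{j(i)}]$. By pigeonholing, we may assume that the $t_i$ do not depend on $Q$.

For $v^-\leq v\leq v^+$, counting $B[v]$-cells gives
\[
\ell(v)\leq\uF(\tau-r,B[v])\leq\psi(v):=\ell(v^-)+\sum_i\dim W_i\,\max(v_{j(i)}-t_i,0).
\]
The convex function $\psi$ agrees with $\ell$ at $v^-$, and also at $v^+$ by Step 3. It is therefore affine on the segment joining them. So is each of its terms, which forces each $t_i$ to be an endpoint of its interval. Then $\psi$ is affine on the whole box. It dominates $\ell$ and agrees with it at the centre, so $\psi=\ell$.

Thus $S_Q=(V_Q\cap B^-)+R$ for a submodule $V_Q$ with dimension vector $\alpha$. Take $h=\eps\min_j\lambda_j^+$, and cut these sets into plates. Each $B[-h]$-cell meets $e^{o(N)}$ plates, and we keep the most likely one.
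\end{proof}

\subsection{Commutators}
For a submodule $V^+\subseteq\kg$, a vector $u\in\R^{m+1}$ and $a>0$, set
\[
B(V^+,u,a)=\bigl(B_1^{V^+}+e^{-aN}B_1^{(V^+)^\perp}\bigr)[u]\subseteq B_u.
\]
The next proposition says that a walk which is uniform along $V^+$, and has no entropy across it, forces $V^+$ to be nearly closed under brackets.

\begin{proposition}[Commutators]\label{pr:comm}
Let $V^+=V\oplus\kz_0$, where $V\subseteq\kg'$ is a submodule and $\kz_0\subseteq\kz$. Suppose that $D=B(V^+,u,a)$ has positive margin, and use the norm with unit ball $D$. Let $\beta\colon V\times V\to(V^+)^\perp$ be the corresponding component of the Lie bracket. Let $0<r\leq a$. Assume that $D\subseteq e^{-rN}B_1^\kg$, that the bracket minus $\beta$ has norm at most $e^{-rN}$, and that
\[
\uF(\tau',B_{u+(t,\dots,t)})\geq\uF(\tau,D)+t\dim V^+\qquad(\tau'\in[\tau-r,\tau],\ t\in[0,r]).
\]
Then $\|\beta\|\leq e^{-crN}$, where $c>0$ depends only on $\mu$.
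\end{proposition}

\begin{proof}
Set $A=\uF(\tau,D)$, and pass to a sub-walk with $F(\tau,D)=A$. Let $h=c_1r$ with $c_1$ small, let $x=x_{\tau-h}$, and let $g$ be the product of the steps from $\tau-h$ to $\tau$. Take two copies $g_1,g_2$ of $g$, conditionally independent given $x$. All entropies below are conditional on $(g_1,g_2)$.

Write vectors as $(v,z)\in V^+\oplus(V^+)^\perp$, and split $H$-shapes and their translates accordingly. Extend $\beta$ by zero on $\kz_0$. The shapes $S_i=g_i^{-1}D=S_i^+\oplus S_i^\perp$ lie between $e^{-ChN}D$ and $e^{ChN}D$. We have $\vol S_i^+=\vol D^+$, and $\beta(S_i^+,S_i^+)\subseteq S_i^\perp$ by equivariance. Put
\[
\rho=e^{-2ChN},\qquad D^\flat=\rho D^+\oplus\rho^{-1}D^\perp,\qquad\Delta=\dim V^+\log(1/\rho).
\]
On vectors of norm $O(\rho^{-1})$, the group law is
\[
(v,z)(v',z')=\bigl(v+v',\ z+z'+\tfrac12\beta(v,v')\bigr)
\]
with an error much smaller than $\rho$. Indeed, in an iterated bracket $\beta$ cannot be applied twice in succession.

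We have $D^\flat\subseteq B_{u+(t,\dots,t)}$ with $t=2Ch$. The hypothesis, Corollary~\ref{cor:mono} and \eqref{eq:lip} give, up to $o(N)$,
\begin{equation}\label{eq:comm}
\Ent(x;S_i)\leq AN,\qquad\Ent(x;D\cap D^\flat)\leq AN+\Delta\leq\Ent(x;D^\flat).
\end{equation}

Starting from $x$, resample three times from the conditional law given the current cell: first of $S_1$, then of $S_2$, then of $S_1$. This gives points $x^1,x^2,x^3$ with the same law as $x$, and increments $(v_1,z_1),(v_3,z_3)\in S_1$ and $(v_2,z_2)\in S_2$. The $D^\flat$-cell of $x^i$ is determined, up to boundedly many choices, by the previous point and by $v_i$ at resolution $\rho$. By \eqref{eq:comm}, $v_i$ has entropy at least $\Delta-o(N)$ at this resolution, given all the previous points. This is the largest possible value. Put $w=v_1+v_3$. It follows that $v_1$ still has entropy $\Delta-o(N)$ given $x$ and the cells of $v_2$ and $w$.

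On the other hand, $x$, $v_2$ and $w$ determine the $D^\flat$-cell of $x^3$, up to boundedly many choices. By \eqref{eq:comm}, they determine its $(D\cap D^\flat)$-cell up to entropy $o(N)$. So they determine, at unit resolution and up to entropy $o(N)$, the second coordinate of the total displacement, which is
\[
z_1+z_2+z_3+\beta(v_2,v_1)+\tfrac12\beta(w,v_1)+\tfrac12\beta(w,v_2).
\]
Let $S'=S_1^\perp+S_2^\perp+D^\perp$. The terms $z_i$ and $\beta(w,v_1)$ lie in $S'$, and $\beta(w,v_2)$ is known. Hence $\beta(v_2,v_1)$ has conditional entropy $o(N)$ at resolution $S'$.

Now suppose that a vector has nearly maximal entropy in an ellipsoid, and that a linear map has norm $M$ on this ellipsoid and norm $O(1)$ on the cells. Then the image has entropy at least $\log M-o(N)$ at unit resolution. Apply this to $v_1$. It shows that $\beta(v_2,\cdot)\colon S_1^+\to S'$ has norm $e^{o(N)}$ with high probability. Applying it to $v_2$, we conclude that with high probability
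\begin{equation}\label{eq:incl}
\beta(S_2^+,S_1^+)\subseteq e^{o(N)}S'.
\end{equation}

By (F3), an element of $H$ of norm $e^{o(N)}$ carries $(\xi(g_1),\xi(g_2))$ to the standard pair of opposite flags. We may therefore assume that $S_1$ and $S_2$ have radii $e^{-h\chi(\sigma)N}$ and $e^{-h\chi(\sigma')N}$ on the space of weight $\chi$. Here $\sigma'$ is the image of $\sigma$ under the longest element of the Weyl group.

Let $W_1,W_2\subseteq V$ be irreducible. Let $\chi_1$ be the lowest weight of $W_1$ and $\chi_2$ the highest weight of $W_2$. The number $-\chi_1(\sigma)-\chi_2(\sigma')$ is strictly larger than each of
\[
-(\chi_1+\chi_2)(\sigma),\qquad-(\chi_1+\chi_2)(\sigma'),\qquad0.
\]
So \eqref{eq:incl} shows that $\beta$ has norm at most $e^{-chN}$ on the product of these two weight spaces. Their tensor product generates the $H$-module $W_1\otimes W_2$, because opposite pairs are Zariski-dense in $\cF^2$. Since $\beta$ is equivariant, the proposition follows.
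\end{proof}

\section{From avoidance to full dimension}\label{sec:full}

\bfparagraph{Smooth walks.}
To deal with the centralizer, we average over it. Let $\cZ$ be an ellipsoid in the unit ball of $\kz$ with $[\cZ,\cZ]\subseteq e^{o(N)}\cZ$. A walk is \emph{$\cZ$-smooth} if $x_k=\exp(w)y_k$, where $y_{k+1}=g_ky_k$ and the law of $(w,y_{-n},(g_k))$ is at most $e^{o(N)}\operatorname{Unif}(\cZ)\otimes\nu\otimes\mu^{\otimes n}$. It is \emph{smooth} if $\cZ$ is the unit ball. These properties pass to sub-walks.

Given $y_\tau$, the law of $w$ is close to uniform on average. So for every $H$-shape $D$ of positive margin,
\[
\Ent(x_\tau;D\mid y_\tau)=\log[\cZ:\cZ\cap D]+o(N).
\]
Therefore
\[
J(\tau,D):=F(\tau,D)-\lim\frac{\log[\cZ:\cZ\cap D]}N
\]
is the normalized mutual information between $y_\tau$ and the $D$-cell of $x_\tau$. In particular, it does not increase when $D$ grows. The difference $F-J$ depends only on $\cZ$ and $D\cap\kz$.

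\bfparagraph{Admissible walks.}
We define a class $\cW$ of smooth walks on $(-\infty,0]$, in two cases.
\begin{enumerate}[label=(\Alph*)]
\item In the setting of Theorem~\ref{thm:A}, we require that for every $t>0$, almost surely and for all $k$, $\theta_{e^{tN}}(x_k)\geq e^{-(C_0t+o(1))N}$.
\item In the setting of Theorem~\ref{thm:B}, we have $\kz=0$. We fix $\kappa>0$ and require that for every $t>0$ and all $k$, the point $x_k$ lies in any given ball of radius $e^{-tN}$ with probability at most $e^{-(\kappa t-o(1))N}$.
\end{enumerate}
The class $\cW$ is stable under passing to sub-walks, shifting the origin of time into the past, replacing $N$ by a constant multiple, and diagonal limits.

\begin{proposition}[Full dimension]\label{pr:full}
Every walk in $\cW$ has $F(0,B_{(1,\dots,1)})=\dim\kg$.
\end{proposition}

The proof occupies the rest of the section. We assume that the proposition fails.

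\subsection*{Step 1: the least entropy is piecewise linear}
On the cone $\cC=\{u\in\R_{>0}^{m+1}:\max u<\frac32\min u\}$, the shape $B_u$ has margin at least $\frac12\min u$. Define
\[
\Phi(u)=\inf_{\cW}J(0,B_u).
\]
By the stability properties of $\cW$, the infimum is attained, $\Phi$ is Lipschitz and homogeneous of degree one, and $J(\tau,B_u)\geq\Phi(u)$ for all $\tau\leq0$. Decreasing $u_0$ cannot increase $J$, and by \eqref{eq:lip} it cannot decrease it. So $\Phi$ does not depend on $u_0$.

Let $u$ be a point where $\Phi$ is differentiable, with gradient $\alpha\in\R^m$. Take a walk attaining $\Phi(u)$, and let $M$ be a large integer. By Lemma~\ref{lem:cells}, we may assume that it visits the least possible number of $B_u$-cells at time $0$. We may also assume that at time $-1/M$ it has no heavy $B_u[v]$-cell, for all $v$ in an $M^{-2}$-net of $\{|v|\leq1/M\}$.

Use $N/M$ as the new parameter and $F(0,B_u)N$ as the offset. With monotonicity in time, these bounds on cells give the inequalities of a contact at $(0,B_u)$, of radius $1$ and slope $\alpha$, with errors that tend to $0$ as $M\to\infty$. A diagonal argument gives an actual contact. By Proposition~\ref{pr:plates}, $\alpha$ is the dimension vector of a submodule.

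By Euler's identity, $\Phi(u)=\alpha\cdot u$ at such points. So the continuous function $\Phi$ agrees everywhere with one of finitely many linear forms, and it is linear on each chamber that they define. By assumption $\Phi(1,\dots,1)<\dim\kg'$. Hence there is an open subcone $\cC_0$ on which
\[
\Phi(u)=\alpha\cdot u,\qquad\text{with }\alpha\neq(\dim\kg_1,\dots,\dim\kg_m).
\]
In case (B) we have $\Phi>0$, so $\alpha\neq0$.

\subsection*{Step 2: the direction of the plates}
Fix $u\in\cC_0$. Take a walk attaining $\Phi(u)$ and visiting the least possible number of $B_u$-cells at time $0$. By monotonicity, all its sub-walks have a contact at $(\tau,B_u)$ for every $\tau\leq0$, with slope $\alpha$ and a fixed small radius. Let $h$ and $\ell$ be as in Proposition~\ref{pr:plates}, and put $u'=u-(0,h,\dots,h)\in\cC_0$. We claim the following.
\begin{quote}
There are a submodule $V\subseteq\kg'$ with dimension vector $\alpha$, and a walk $x=\exp(w)y$ in $\cW$, such that $x_{-1}$ visits at most $e^{(\ell(-h)+o(1))N}$ cells of $B_{u'}$. In each of them it lies in a single plate, whose direction is within $e^{-hN+o(N)}$ of $\Ad(\exp w)V$.
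\end{quote}
In case (B), a submodule is determined by its dimension vector, and the claim is Proposition~\ref{pr:plates}. Consider case (A).

Let $h'>0$ be small compared with $h$, and let $T\in1+h'\mathbb N$. Apply Proposition~\ref{pr:plates} successively at the times $-1,-1-h',\dots,-T$. Write $V(x_\tau)$ for the direction of the plate containing $x_\tau$. Let $w'$ be a conditionally independent copy of $w$ given the path $y$, and set $x'=\exp(w')y$ and $z=\exp(w')\exp(-w)$. We show that with high probability, at these times,
\begin{equation}\label{eq:inv}
\dist\bigl(V(x_{\tau+h'}),V(x_\tau)\bigr)\leq e^{-hN},\qquad
\dist\bigl(V(x'_\tau),\Ad(z)V(x_\tau)\bigr)\leq e^{-hN}.
\end{equation}

Both assertions compare the plates of $x_\tau$ and $kx_\tau$, where $k$ is either a product of steps or $z$. In both cases $\|\Ad k^{\pm1}\|\leq e^{O(h')N}$, and $k$ has mutual information $o(N)$ with $x_\tau$. Suppose that an assertion fails on an event of probability bounded below, and restrict to that event.

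Given $k$ and the $B_u[-h]$-cell of $x_\tau$, there are $e^{O(h')N}$ possible plates for $kx_\tau$. Pull such a plate back by $k$. Some unit linear form vanishes on its direction and has norm $\gg e^{-hN}$ on $V(x_\tau)$. So its intersection with the plate of $x_\tau$ meets at most $e^{(2h\dim V_Q-h+O(h'))N}$ cells of $B_u[h]$. This gives $F(\tau,B_u[h])\leq\ell(h)-h+O(h')<\ell(h)$, a contradiction. This proves \eqref{eq:inv}.

Consequently, with high probability $V(x'_{-1})$ is $O_T(e^{-hN})$-close to $\Ad(\exp w')V$, where
\[
V=\Ad(\exp(-w))V(x_{-T})
\]
depends only on $(w,y_{-T})$. Condition on a typical value of $(w,y_{-T})$. Outside an event of probability $o(1)$, the conditional law of $w'$ and of the later steps is at most $e^{o(N)}$ times the product law. So $x'$ becomes a smooth walk on $[-T,0]$ with a deterministic $V$. It visits only cells that were visited before, and it still satisfies (A), which is an almost sure condition. Letting $T\to\infty$ diagonally proves the claim.

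\subsection*{Step 3: slicing along the centralizer}
Consider the linear map $\kz\to\Hom(V,\kg'/V)$ given by the bracket. For a small enough $a\in(0,h)$, each of its singular values is either at least $e^{-o(N)}$ or at most $e^{-aN}$. Let $\kz=\kz_0\oplus\kz_1$ be the corresponding orthogonal decomposition, where $\kz_0$ carries the small singular values. Set
\[
V^+=V\oplus\kz_0,\qquad\cZ=B_1^{\kz_0}+e^{-aN}B_1^{\kz_1}.
\]
Brackets of $\kz_0$ with $V^+$ lie in $V^+$ up to an error $e^{-aN+o(N)}$. For $[\kz_0,\kz_0]$, this is because the bracket of two elements which nearly preserve $V$ nearly preserves $V$. In particular $[\cZ,\cZ]\subseteq e^{o(N)}\cZ$.

Pass to a sub-walk and translate it by a bounded element of $Z$. We may then write $\exp w=\exp(w_1)\exp(w_0)$, with $w_i\in\kz_i$ in a ball of radius $e^{-o(N)}$ so small that $w_1\mapsto\Ad(\exp w_1)V$ is $e^{o(N)}$-bi-Lipschitz on it. The direction of the plate determines $w_1$ up to $e^{-aN+o(N)}$. So each visited cell is compatible with $e^{o(N)}$ of the cubes of side $e^{-aN}$ in $\kz_1$.

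Condition $w_1$ to lie in a typical cube, and translate the walk by $\exp(-w_1^*)$, where $w_1^*$ is the centre of the cube. We obtain a $\cZ$-smooth walk, which we call the \emph{slice}. It still satisfies (A) or (B). Its plates at time $-1$ have direction $e^{-aN+o(N)}$-close to $V$, and the number of visited cells has been divided by $e^{(a\dim\kz_1-o(1))N}$.

Fix $a'>0$ small compared with $a$, and put $D_s=B(V^+,su',a')$ for $s\in(0,1]$. Counting cells, we see that every sub-walk of the slice satisfies
\begin{equation}\label{eq:upper}
J(-1,B_{u'})\leq J(-1,D_1)\leq\alpha\cdot u'.
\end{equation}
Every sub-walk of the slice also satisfies
\begin{equation}\label{eq:lower}
J(\tau,D)\geq\alpha\cdot v\qquad\text{for $H$-shapes }D\subseteq B_v,\ v\in\cC_0,\ \tau\leq0.
\end{equation}
Indeed, let $w''$ be independent and uniform in $B_1^\kz$. The walk $\exp(w'')x$ belongs to $\cW$, so its $B_v$-cell has entropy at least $(\alpha\cdot v+v_0\dim\kz)N-o(N)$. Given $y_\tau$, this entropy is at most $v_0N\dim\kz+o(N)$. The cell is determined by $w''$ and the $D$-cell of $x_\tau$, up to boundedly many choices. So \eqref{eq:lower} follows from the data processing inequality.

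\subsection*{Step 4: reaching the macroscopic scale}
Let $\underline J$ be the infimum of $J$ over the sub-walks of the slice. Call $(\tau,s)$ \emph{good} if $D_s$ has positive margin and $\underline J(\tau,D_s)=s\,\alpha\cdot u'$. By \eqref{eq:upper} and \eqref{eq:lower}, $(-1,1)$ is good. In this step, constants may depend on $u'$ and $\cC_0$.

In the norm given by $D_s$, every component of the bracket other than $V\times V\to(V^+)^\perp$ has norm at most $e^{-csN}$. We claim that if $(\tau,s)$ is good, then $D_s$ has margin at least $c\min(s,a')$. This is clear when $s$ exceeds a large multiple of $a'$. Otherwise $s$ is small compared with $a$. For $D_s$ and for the shapes $B_{su'+(t,\dots,t)}$ with $t\leq a'$, the difference $F-J$ then comes from $\kz_0$ alone. So \eqref{eq:lower} gives the hypothesis of Proposition~\ref{pr:comm}, with $r=c\min(s,a')$. This proves the claim.

By \eqref{eq:lower}, a good pair $(\tau,s)$ is a contact of slope $\alpha$ and radius $r=c\min(s,a')$. Proposition~\ref{pr:plates} lets us enlarge the $\kg'$-part of $D_s$ to that of $D_{s'}$, where $s'=s-c'r$, and keep equality in \eqref{eq:lower} at time $\tau-r$. Enlarging the $\kz$-part afterwards cannot increase $J$. So $(\tau-r,s')$ is good.

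Iterating, $s$ tends to $0$, and the total time spent is bounded. By monotonicity, there is a time $\tau$ such that $(\tau,s)$ is good for arbitrarily small $s$. This has two consequences.

First, these shapes $D_s$ have positive margin, so $V^+$ is closed under brackets up to an error $e^{-a'N+o(N)}$. By the \L ojasiewicz inequality on the variety of submodules, $V^+$ is $e^{-2tN}$-close to an $H$-invariant subalgebra $\kl$, for some $t\in(0,a'/2)$. The submodule $\kl\cap\kg'$ has dimension vector $\alpha$, so $\kl\neq\kg$.

Second, $\uF(\tau,L_s)=O(s)$ for the $H$-shapes $L_s=B^\kl_{e^{-sN}}+B^\kg_{e^{-tN}}$, where $0<s<t$. By Lemma~\ref{lem:cells} and a diagonal argument with $s\to0$, some sub-walk lies at time $\tau$ in a single set of the form $B^G_{e^{-tN}}\exp(B^\kl_{e^{-o(N)}})x_*$. By monotonicity we can repeat this at time $\tau-\eps$, for any fixed $\eps>0$. We take $\eps$ small, and from now on work with the resulting sub-walk.

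Thus there are deterministic $b_1,b_2\in G$ of norm $e^{o(N)}$ such that
\begin{equation}\label{eq:trap}
x_{\tau-\eps}=p\,b_1\Lambda,\qquad x_\tau=q\,b_2\Lambda,\qquad g\,p\,b_1=q\,b_2\gamma.
\end{equation}
Here $g$ is the product of the steps between these times, $\gamma\in\Lambda$ has norm $e^{O(\eps)N}$, and $p,q\in B^G_{e^{-tN}}\exp(B^\kl_{e^{-o(N)}})$. We may assume that $p$ and $q$ lie within the injectivity radius, so that they are functions of $x_{\tau-\eps}$ and $x_\tau$.

Finally, \eqref{eq:upper}, \eqref{eq:lower} and monotonicity force equality in \eqref{eq:sub} for the shape $B_{u'}$. In other words:
\begin{equation}\label{eq:furst}
\text{$g$ and the $B_{u'}$-cell of $x_\tau$ have mutual information $o(N)$.}
\end{equation}

\subsection*{Step 5: closing}
We reach a contradiction in each of two cases.

\bfparagraph{Case 1: $\alpha\neq0$ and $\kl$ is an ideal.}
This covers (B). The group $G$ is not simple, so $\Lambda$ is arithmetic by Margulis' theorem. As $\bG$ is $\Q$-simple and adjoint, a non-trivial element of $\bG(\Q)$ has a non-trivial component in every simple factor. By Liouville's inequality, the components of a non-trivial element of $\Ad(\Lambda)$ of norm at most $Q\geq2$ are at distance at least $Q^{-C}$ from the identity.

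Take two copies $(p,q,\gamma)$ and $(p',q',\gamma')$ of the data in \eqref{eq:trap}, conditionally independent given $g$. In a simple factor outside $\kl$, the component of $\gamma^{-1}\gamma'$ is $e^{-(t-O(\eps))N}$-close to the identity. So $\Ad\gamma=\Ad\gamma'$, and
\[
\Ad(g\,p'p^{-1}g^{-1})=\Ad(q'q^{-1})
\]
is bounded.

The law of $(p,p',g)$ is close to the product of the laws of $p$ and $p'$ with $\mu^{*\lfloor\eps N\rfloor}$. Apply (F2) to the conjugation action on $\End(\kg)$. It shows that $\|\Ad(p'p^{-1})^\perp\|\leq e^{-c\eps N}$ with high probability. Hence $\log(p'p^{-1})$ is $O(e^{-c\eps N})$-close to $\kz$.

This event has probability at least $e^{-o(N)}$ when $p$ and $p'$ are independent. So some sub-walk lies, at time $\tau-\eps$, within $O(e^{-c\eps N})$ of a single bounded piece of $Z$-orbit. Averaging it over $\exp(B_1^\kz)$, we get $\Phi(v)=0$ for all small $v\in\cC_0$. This contradicts $\alpha\neq0$.

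\bfparagraph{Case 2: $\alpha=0$, or $\kl$ is not an ideal.}
We are in case (A). Put $\ks=\kh$ if $\alpha=0$, and $\ks=\kl$ otherwise. If $\alpha=0$, then $\kl\subseteq\kz$. So in both cases $\ks$ is normalized by $H$ and by $\exp\kl$, and it is not an ideal. Ideals are isolated among subalgebras of $\kg$, by Whitehead's lemma. Hence $\ks$ stays at a positive distance from all $G$-invariant subspaces.

Let $\gamma,\gamma'$ run over the possible values of the lattice element in \eqref{eq:trap}, viewed in $\bG(\Q)$. Let $\cE\subseteq\End(\tg)$ be the real algebra generated by the elements $\gamma^{-1}\gamma'$. It has a basis consisting of words of bounded length, which are integer matrices of norm $e^{O(\eps)N}$. By \eqref{eq:trap}, these matrices preserve $b_1^{-1}\ks$ up to an error $e^{-(t-O(\eps))N}$. By Cramer's rule, so does every unit element of $\cE$. For small $\eps$, it follows that $\cE$ does not contain $\Ad(G)$.

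Let $\bG$ act on $\End(\tg)$ by left multiplication, and let $v$ be the wedge product of the above basis. It is an integer vector of norm $e^{O(\eps)N}$. It is not fixed by $\bG$, since $\cE$ contains the identity. The subspace $\gamma\cE$ does not depend on $\gamma$, so $\gamma v=\pm v'$ for a deterministic vector $v'$. Put
\[
w=(p\,b_1v)^\perp,\qquad w'=(q\,b_2v')^\perp.
\]
By \eqref{eq:trap}, $gw=\pm kw'$ for some $k\in K$. The group $K$ acts isometrically and commutes with $H$.

The vector $w$ is a function of $x_{\tau-\eps}$. By (F2), $\|gw\|\geq2\|w\|$ with high probability. Set $c_0=\min u'$ and $\rho=e^{-(c_0-C\eps)N}$, with $C$ large. The $B_{u'}$-cell of $x_\tau$ determines $w'$ with an error that remains below $\rho$ after applying $g^{-1}$. By \eqref{eq:furst} and (F2), we have $\|g^{-1}w'\|\geq\|w'\|-2\rho$ with high probability. Thus
\[
\|w\|=\|g^{-1}w'\|\geq\|gw\|-2\rho\geq2\|w\|-2\rho,
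\]
and $\|w\|\leq2\rho$.

Let $\km$ be the annihilator of $v$ in $\tg$. It is a proper rational subalgebra, with an integer basis of norm $e^{O(\eps)N}$. Since $p\,b_1v$ is nearly $H$-fixed, every unit vector of $\kh$ is $e^{O(\eps)N}\rho$-close to $\Ad(p\,b_1)\km$. In particular $\km\neq0$, and $\Ad(p\,b_1)\km$ is $\kh$-invariant up to the same error. As $\kh$ is perfect, the corresponding monomial at $x_{\tau-\eps}$ is $H$-fixed up to an error $e^{O(\eps)N}\rho$. Its norm is $e^{O(\eps)N}$. Hence, for a constant $C$ independent of $\eps$,
\[
\theta_{e^{C\eps N}}(x_{\tau-\eps})\leq e^{-(c_0-C\eps)N}
\]
with high probability. For small $\eps$ this contradicts (A). The proof of Proposition~\ref{pr:full} is complete.\qed

\section{Proof of the main statements}\label{sec:main}

We return to finite scales.

\begin{proposition}[From avoidance to equidistribution]\label{pr:final}
Given $c,C>0$, there is $\eps>0$ with the following property. Let $\delta\in(0,\eps]$ and $n\geq|\log\delta|$. Let $\nu$ be a measure on $X$ of mass at most $1$, and set $\nu_k=\mu^{*k}*\nu$. Suppose that for all $k\in[n-\frac12|\log\delta|,n]$ and $r\in[\delta^{-C\eps},\delta^{-1}]$ we have $\nu_k\{\inj\leq r^{-1}\}\leq Cr^{-c}$, and also:
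\begin{enumerate}[label=(\Alph*)]
\item $\nu_k\{\theta_r\leq r^{-C_0}\}\leq Cr^{-c}$, in the setting of Theorem~\ref{thm:A};
\item $\nu_k(B_{1/r}(x))\leq Cr^{-c}$ for all $x\in X$, in the setting of Theorem~\ref{thm:B}.
\end{enumerate}
Then $|\nu_n(f)-\nu(X)m_X(f)|\leq\delta^\eps$ whenever $\|f\|_{\Lip}\leq1$.
\end{proposition}

\begin{proof}
Replace $\nu$ by its average under $\exp(w)$, where $w$ is uniform in the ball of radius $\delta^\eps/10$ in $\kz$. This changes $\nu_n(f)$ by at most $\delta^\eps/10$, and changes the hypotheses only by constants. We may assume $m_X(f)=0$.

We first recall the endgame argument of \cite[\S4.4]{BH24}. By the exponential moment and the spectral gap, there are $\beta,c_1>0$ and $C_1\geq1$ such that
\[
\|P_\mu^kf\|_{C^{0,\beta}}\ll e^{C_1k},\qquad\|P_\mu^kf\|_{L^2}\ll e^{-c_1k},
\]
with $\beta\leq1$. Put $\tau_0=\beta/(2C_1)$ and $\eta=c_1\tau_0/2$. Let $\nu'$ be a measure of mass at most $1$, carried by $\{\inj\geq e^{-N/2}\}$, which gives mass $O(e^{-(\dim\kg-\eta)N})$ to all balls of radius $e^{-N}$. Its mollification at this scale has density $O(e^{\eta N})$. So for $k=\lfloor\tau_0N\rfloor$,
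\begin{equation}\label{eq:end}
|\nu'(P_\mu^kf)|\ll e^{C_1k-\beta N}+e^{\eta N-c_1k}\ll e^{-\beta N/2}+e^{-\eta N}.
\end{equation}

For an integer $M\geq4$, set $N=|\log\delta|/M$. Partition $\{\inj\geq e^{-N/2}\}$ into cells of diameter comparable to $e^{-N}$. Call a cell \emph{heavy} if its $\nu_{n-k}$-mass exceeds $e^{-(\dim\kg-\eta)N}$. We claim that for some $M$, and all small enough $\eps$, the heavy cells have total mass at most $\delta^\eps/10$.

Suppose not. For each $M$ we then have a sequence of counterexamples with $\eps\to0$, along which $\delta^\eps=e^{-o(N)}$. Consider the $\lfloor(M/2-1)N\rfloor$ steps preceding time $n-k$, conditioned on ending in a heavy cell. We conditioned on an event of probability at least $e^{-o(N)}$. By (F1) and the hypotheses, we may discard the paths that violate (b), or that violate condition (A) of Section~\ref{sec:full} for some $t<M$. In case (B), the required bound on balls holds for $t<M$, with $\kappa=c$.

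This gives a smooth walk on $[1-M/2,0]$ with $F(0,B_{(1,\dots,1)})\leq\dim\kg-\eta$, since there are at most $e^{(\dim\kg-\eta)N}$ heavy cells. Letting $M\to\infty$ diagonally, we obtain a walk in $\cW$ contradicting Proposition~\ref{pr:full}. The claim follows.

Fix such an $M$. Apply \eqref{eq:end} to the restriction of $\nu_{n-k}$ to the cells that are not heavy. The remaining part has mass at most $\delta^\eps/10+C\delta^{c/(2M)}$, and $\|f\|_\infty\leq2$. The total error is at most $\delta^\eps$ when $\eps$ is small enough and $\delta\leq\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\eps$ be given by Proposition~\ref{pr:final} for the constants of Lemma~\ref{lem:avoid}, and small enough that $2^{-1/\eps}\leq\eps$. Set $\delta=R^{-1/\eps}$. If $A$ is large, then $W_{4/\delta}\subseteq W_{R^A}$. By Lemma~\ref{lem:comp}, the assumption on $n$ then gives
\[
n\geq|\log\delta|+C_0\bigl(|\log\theta_{1/\delta}(x)|+\dist(x,x_0)\bigr).
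\]
Lemma~\ref{lem:avoid} provides the hypotheses of Proposition~\ref{pr:final} for $\nu=\delta_x$, and $\delta^\eps=R^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The two results of \cite{BH24} quoted below are proved there for all semisimple groups without compact factors.

(i) We may assume $\kappa\leq1$. Restrict $\nu$ to $\{\inj>\delta^\eps\}$, at a cost of $2\nu\{\inj\leq\delta^\eps\}$. By \cite[Lemma 4.8]{BH24}, there is $s\in(0,1]$ such that for all $k\geq0$, $r\geq1$ and $\rho\in(0,1)$,
\begin{align*}
\nu_k\{\inj\leq r^{-1}\}&\ll r^{-s}\rho^{-1}+\nu\{\inj\leq\rho\},\\
\sup_x\nu_k(B_{1/r}(x))^2&\ll r^{-s}\rho^{-1}+\sup_x\nu(B_\rho(x))+\nu\{\inj\leq\rho\}.
\end{align*}
Taking $\rho=r^{-s/2}$ gives the hypotheses of Proposition~\ref{pr:final}, with $c=\kappa s/4$ and some $C\geq2/s$.

(ii) By \cite[Theorem 3.3]{BH24}, there are $A',C,\kappa>0$ such that $\mu^{*k}*\delta_x$ gives mass at most $C\rho^\kappa$ to every ball of radius $\rho\geq\delta$, provided that
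\[
k\geq|\log\delta|+A'\max\{|\log\dist(x,W_{\mu,1/\delta})|,\ \dist(x,x_0)\}.
\]
For such $k$, after increasing $A'$, \cite[Proposition 3.11 and Lemma 3.14]{BH24} give $\mu^{*k}*\delta_x\{\inj\leq r^{-1}\}\ll r^{-c}$. Apply Proposition~\ref{pr:final} with $\delta=R^{-1/\eps}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bekka} M.~B. Bekka, On uniqueness of invariant means, \emph{Proc. Amer. Math. Soc.} 126 (1998).
\bibitem{BH24} T. B\'enard and W. He, Multislicing and effective equidistribution for random walks on some homogeneous spaces, arXiv preprint, 2024.
\bibitem{BH25} T. B\'enard and W. He, Effective equidistribution of random walks on simple homogeneous spaces, arXiv:2511.13512.
\bibitem{BZ} T. B\'enard and Z. Zhang, Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime, arXiv:2605.27008.
\bibitem{BQ12} Y. Benoist and J.-F. Quint, Random walks on finite volume homogeneous spaces, \emph{Invent. Math.} 187 (2012).
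\bibitem{BQ13} Y. Benoist and J.-F. Quint, Stationary measures and invariant subsets of homogeneous spaces (III), \emph{Ann. of Math.} 178 (2013).
\bibitem{BQ16} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.
\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus, \emph{J. Amer. Math. Soc.} 24 (2011).
\bibitem{EK} M. Einsiedler and A. Katok, Invariant measures on $G/\Gamma$ for split simple Lie groups, \emph{Comm. Pure Appl. Math.} 56 (2003).
\bibitem{EMV} M. Einsiedler, G. Margulis and A. Venkatesh, Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces, \emph{Invent. Math.} 177 (2009).
\bibitem{EM} A. Eskin and G. Margulis, Recurrence properties of random walks on finite volume homogeneous manifolds, in \emph{Random walks and geometry}, de Gruyter, 2004.
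\bibitem{HS} W. He and N. de Saxc\'e, Semisimple random walks on the torus, arXiv:2204.11453.
\bibitem{LMW} E. Lindenstrauss, A. Mohammadi and Z. Wang, Effective equidistribution for some one parameter unipotent flows, \emph{Ann. of Math.} 204 (2026).
\bibitem{LMY} E. Lindenstrauss, A. Mohammadi and L. Yang, Polynomially effective equidistribution for unipotent orbits in products of $\mathrm{SL}_2$ factors, arXiv:2601.09983.
\bibitem{PR} S. Page and R.~W. Richardson, Stable subalgebras of Lie algebras and associative algebras, \emph{Trans. Amer. Math. Soc.} 127 (1967).
\bibitem{Shalom} Y. Shalom, Explicit Kazhdan constants for representations of semisimple and arithmetic groups, \emph{Ann. Inst. Fourier} 50 (2000).
\end{thebibliography}

\end{document}
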